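\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\link}{{\rm link}}
\newcommand{\sd}{{\rm sd}}
\newcommand{\eE}{{\mathcal E}}
\newcommand{\fF}{{\mathcal F}}
\newcommand{\kK}{{\mathcal K}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\sm}{{\smallsetminus}}

\begin{document}
\title[Theta sheaves and the Singer conjecture]
{Barycentric subdivisions, theta sheaves and the Singer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textit{Mathematics Subject Classifications}: Primary: 20F55;
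Secondary: 05E45, 06A07, 20J05}
\thanks{\textit{Key words and phrases}. Barycentric subdivision,
right-angled Coxeter group, $\ell^2$-Betti number, Singer conjecture,
theta polynomial, anisotropy}

\begin{abstract}
The Singer conjecture predicts that the right-angled Coxeter group of a
flag triangulation of a sphere has $\ell^2$-homology only in the middle
degree. This paper proves the conjecture for the barycentric subdivision
of every regular cell decomposition of a sphere, in all dimensions,
together with its analogue for mod 2 homology growth. The main tool is a
sheaf which plays the role of the theta polynomial of Athanasiadis. An
$\ell^2$-version of his locality formula then extends the result to many
triangulations which are not barycentric subdivisions.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The $\ell^2$-homology of the right-angled Coxeter group $W_L$ of a flag
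simplicial complex $L$ was studied by Davis and Okun~\cite{DO01}, in order
to approach the Charney--Davis conjecture~\cite{CD95} (see
Section~\ref{sec:back} for definitions). If $L$ triangulates the
$(n-1)$-dimensional sphere, then $W_L$ acts properly and cocompactly on a
contractible $n$-manifold. The Singer conjecture then asserts that the
$\ell^2$-Betti numbers of $W_L$ vanish in all degrees other than $n/2$.
For even $n$ this implies the Charney--Davis inequality
$(-1)^{n/2} h(L,-1) \ge 0$. Davis and Okun proved the conjecture for
$n \le 4$.

Barycentric subdivisions of regular cell decompositions of spheres are a
natural test case, since the Charney--Davis inequality holds for them by
a theorem of Karu~\cite{Ka06}. Davis and Okun~\cite{DO04} proved the
Singer conjecture for these complexes for $n=6$ and $n=8$. Avramidi, Okun
and Schreve~\cite{AOS24} proved it for the barycentric subdivision of the
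boundary of a simplex and, when $n$ is even, for that of any triangulated
sphere. To the best of our knowledge, the problem has remained open for
every odd $n \ge 5$, even for boundaries of simplicial polytopes, and for
general cell decompositions for every even $n \ge 10$. This paper settles
it for all $n$ and all cell decompositions (see Theorem~\ref{thm:main}).
We do not prove the conjecture for arbitrary flag spheres.

Our approach has a numerical parallel in the theta polynomial
\begin{equation} \label{eq:theta}
\theta(\Gamma,x) = h(\Gamma,x) - h(\partial\Gamma,x)
\end{equation}
of a ball $\Gamma$, studied by Athanasiadis~\cite{Ath22}. The sphere
obtained by doubling $\Gamma$ along its boundary has $h$-polynomial
$(1+x) h(\partial\Gamma,x) + 2\theta(\Gamma,x)$. The first summand
vanishes at $x=-1$, so the $\ell^2$-Euler characteristic depends only on
$\theta(\Gamma,x)$. Moreover, $\theta(\Gamma,x)/x$ has the symmetry of
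the $h$-polynomial of a sphere of dimension two less. We show that the
homology of a barycentric subdivision behaves in the same way. Up to a
shift of one degree, it consists of two copies of the homology of a
`theta sheaf', which lives two dimensions lower and to which the argument
applies again.

Two ideas from the literature are essential. First, the theta sheaf
is an instance of the operation $\mathcal D$ of Karu~\cite{Ka06} (see
also~\cite{EK07}), the kernel of a generic surjection from the dual of a
sheaf to the sheaf. Here the surjection cannot be chosen freely, since it
must come from a representation of $W_L$. Second, we show that this
special map is surjective by using anisotropy over a field of rational
functions of characteristic two, an idea due to Papadakis and
Petrotou~\cite{PP20} (see also~\cite{KX22}).

We now outline the paper. Section~\ref{sec:back} collects background.
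Section~\ref{sec:theta} constructs the theta sheaf, shows that the
construction can be iterated (Theorem~\ref{thm:theta}) and explains its
relation to~(\ref{eq:theta}). Section~\ref{sec:vanish} proves the main
result and deduces a vanishing theorem for all regular cell complexes.
Section~\ref{sec:local} lifts the locality formula of~\cite{Ath22} to
$\ell^2$-Betti numbers (Theorem~\ref{thm:local}) and applies it to
further cases of the Singer conjecture.

\section{Complexes, sheaves and Coxeter groups}
\label{sec:back}

This section fixes notation and states the known results that we use.
All complexes and posets are finite, except for the Davis complex.
Homology spheres and balls are taken over $\FF_2$, with the usual
conditions on all links.

\subsection{Simplicial complexes}
The $h$-polynomial of an $(n-1)$-dimensional simplicial complex $\Delta$
is
\[ h(\Delta,x) = \sum_{F \in \Delta} x^{|F|} (1-x)^{n-|F|}. \]
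We call a polynomial $f(x)$ \emph{symmetric with center $n/2$} if
$x^n f(1/x) = f(x)$. The Dehn--Sommerville equations say that
$h(\Delta,x)$ has this property when $\Delta$ is a homology sphere. For
an $(n-1)$-dimensional homology ball $\Gamma$, the polynomials
$h(\partial\Gamma,x)$ and $\theta(\Gamma,x)$ are symmetric with centers
$(n-1)/2$ and $n/2$, and this determines them from their sum
$h(\Gamma,x)$; see \cite[Section~5]{Ath22}.

Triangulations will be geometric. If $\Delta'$ triangulates $\Delta$,
then $\Delta'_F$ denotes its restriction to $F \in \Delta$. The
\emph{carrier} of $G \in \Delta'$ is the smallest $F$ with
$G \in \Delta'_F$. For pure $\Delta$, the locality formula
\cite[Theorem~3.4]{Ath22} states that
\begin{equation} \label{eq:locality}
h(\Delta',x) = \sum_{F \in \Delta} \theta(\Delta'_F,x) \,
h(\sd(\link_\Delta(F)),x),
\end{equation}
where $\sd$ denotes barycentric subdivision and
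$\theta(\{\varnothing\},x) = 1$.

\subsection{Posets and sheaves}
A \emph{poset of rank $n$} will be a poset $P$ with a minimum element
$\hat{0}$, all of whose maximal chains have length $n$. We write $\rho$
for the rank function, $P_+$ for $P \sm \{\hat{0}\}$ and $P_{\le k}$ for
the subposet of elements of rank at most $k$. The simplicial complex of
chains in $P_+$ is denoted by $\sd(P)$; it is flag. We set
$\max \varnothing = \hat{0}$.

We call $P$ a \emph{cell poset} if, for all $p<y$, the order complex of
the open interval $(p,y)$ has the mod 2 homology of a sphere of dimension
$\rho(y)-\rho(p)-2$. In particular, intervals of length two have exactly
two middle elements. We call $P$ \emph{Gorenstein*} if it becomes a cell
poset when a maximum element is added; equivalently, if $\sd(P)$ is a
homology sphere. Face posets of regular cell decompositions of spheres
and of simplicial homology spheres are Gorenstein*.

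Let $P$ be a cell poset of rank $n$ and $K$ be a field of characteristic
two. A \emph{sheaf} $\fF$ on $P$ consists of finite-dimensional
$K$-vector spaces $\fF_p$ and compatible restriction maps
$\fF_y \to \fF_p$, $v \mapsto v|_p$, for $p \le y$. For $p \in P$ we have
a chain complex $C^p(\fF)$ with
\[ C^p_j(\fF) = \bigoplus_{z \ge p, \ \rho(z)=j} \fF_z, \]
whose differential is the sum of the restriction maps along cover
relations. Let $Z_p(\fF)$ be the kernel of the differential on
$C^p_n(\fF)$. The sheaf $\fF$ is \emph{Cohen--Macaulay} if every
$C^p(\fF)$ is exact in all degrees less than $n$. In that case, exactness
at $\fF_p$ and descending induction on $\rho(p)$ show that
\begin{equation} \label{eq:generate}
\fF_p \text{ is spanned by restrictions from elements of rank } n.
\end{equation}

We also need the following standard fact. For $p<y$, let $C^{p,y}$ be the
complex with basis $\{z : p \le z < y\}$, graded by rank, in which the
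boundary of $z$ is the sum of the basis elements it covers. Then the
homology of $C^{p,y}$ is one-dimensional, spanned by the sum of the basis
elements of rank $\rho(y)-1$. Indeed, filter the augmented chain complex
of $(p,y)$ by the rank of the largest element of a chain. The first page
of the resulting spectral sequence is a single row, which is a shift of
$C^{p,y}$.

\subsection{Right-angled Coxeter groups}
\label{subsec:coxeter}
We refer to~\cite{Da08, DO01} for this material. The group $W = W_L$ of a
flag complex $L$ has a generator $s_v$ for each vertex $v$, and relations
$s_v^2 = 1$ and $s_us_v = s_vs_u$ for $\{u,v\} \in L$. Each face $\sigma$
generates a subgroup $W_\sigma \cong (\ZZ/2)^{|\sigma|}$. The \emph{Davis
complex} $\Sigma$ is the contractible cubical complex which has one
$|\sigma|$-dimensional cube for each coset $wW_\sigma$.

Let $\Omega$ be a finite right $W$-set on which every $W_\sigma$ acts
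freely. Then the stabilizers of points of $\Omega$ act freely on
$\Sigma$, and $X(\Omega) = \Omega \times_W \Sigma$ has one cube for each
pair $(\sigma,O)$, where $O$ is a $W_\sigma$-orbit. The facets of this
cube are given by the two $W_{\sigma \sm \{v\}}$-orbits in $O$, for
$v \in \sigma$.

Set $W_0 = W$ and let $W_{i+1}$ be generated by the squares in $W_i$.
These are normal subgroups of 2-power index, they act freely on $\Sigma$
for $i \ge 1$, and every normal subgroup of 2-power index contains one of
them. The faithful Tits representation of $W$ is integral and is trivial
mod 2. Reducing it modulo powers of 2 shows that $\bigcap W_i = \{1\}$.
Hence, by L\"uck's approximation theorem~\cite{Lu94}, the $\ell^2$-Betti
numbers of $W$ are
\begin{equation} \label{eq:luck}
b_j(L) = \lim_{i \to \infty} \frac{\dim H_j(W_i;\QQ)}{[W:W_i]}.
\end{equation}
We write $b(L,x) = \sum_j b_j(L) x^j$ and use the following facts
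from~\cite{DO01}.
\begin{itemize}
\item[(A)] $b(L,-1) = 2^{-n} h(L,-1)$, where $n = \dim(L)+1$.
\item[(B)] $b(L \ast L',x) = b(L,x) \, b(L',x)$ for joins. Moreover,
$b(L,x)$ equals $1$, $1/2$ and $0$ when $L$ consists of zero, one and
two isolated points, respectively.
\item[(C)] Suppose that $L$ is the union of two induced subcomplexes $A$
and $B$. By the Mayer--Vietoris sequence,
$b_j(L) \le b_j(A) + b_j(B) + b_{j-1}(A \cap B)$. If
$b(A \cap B,x) = 0$, then $b(L,x) = b(A,x) + b(B,x)$.
\item[(D)] If $L$ is a flag triangulation of the $(n-1)$-sphere and
$n \le 4$, then $b_j(L) = 0$ for $j \ne n/2$.
\end{itemize}

\section{Theta sheaves}
\label{sec:theta}

This section introduces a class of sheaves and an operation on it which
lowers the rank by two. Throughout, $P$ is a cell poset of rank $n$ and
$K$ has characteristic two. The letters $y$, $r$ and $w$ stand for
elements of rank $n$, $n-1$ and $n-2$, respectively.

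\begin{definition} \label{def:aniso}
A Cohen--Macaulay sheaf $\fF$ on $P$ is called anisotropic if:
\begin{itemize}
\item[(i)] $\dim Z_p(\fF) = \dim \fF_p$ for every $p \in P$;
\item[(ii)] each $\fF_y$ carries a symmetric bilinear form $B_y$, with
$B_y(v,v) \ne 0$ for $v \ne 0$, in such a way that
$\sum_{y>r} B_y(u_y,u'_y) = 0$ for every $r$ and all
$u, u' \in Z_r(\fF)$.
\end{itemize}
\end{definition}

\begin{example} \label{ex:constant} \rm
The constant sheaf $K$ on a Gorenstein* poset is anisotropic, with
$B_y(a,a') = aa'$. Indeed, $C^p(K) = C^{p,\hat{1}}$, where $\hat{1}$ is
the added maximum, and $Z_r(K) = \{(a,a): a \in K\}$.
\qed
\end{example}

Let $n \ge 1$ and let $\fF$ be anisotropic. We adjoin an indeterminate
$c_y$ for each $y$ and extend scalars to $K' = K(c_y : \rho(y)=n)$,
without changing notation. Set $Q = P_{\le n-1}$ and define a sheaf $\eE$
on $Q$ by
\[ \eE_p = \bigoplus_{y>p} \fF_y, \]
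with inclusions as restriction maps. Thus, every $\eE_p$ is a subspace of
$\eE_{\hat{0}}$. For $v, v' \in \eE_{\hat{0}}$ we write
$cv = (c_yv_y)_y$ and $B(v,v') = \sum_y B_y(v_y,v'_y)$. There are two
maps of sheaves $\pi_0, \pi_1 : \eE \to \fF|_Q$, given on $\eE_p$ by
\[ \pi_0(v) = \sum_{y>p} v_y|_p, \qquad \pi_1(v) = \pi_0(cv). \]

\begin{definition} \label{def:theta}
The theta sheaf of $\fF$ is the kernel $\Theta$ of the map
$\pi = (\pi_0,\pi_1) : \eE \to \fF|_Q \oplus \fF|_Q$.
\end{definition}

\begin{theorem} \label{thm:theta}
Let $\fF$ be an anisotropic sheaf on a cell poset $P$ of rank $n \ge 1$.
\begin{itemize}
\item[(a)] The map $\pi$ is surjective and $\Theta_r = 0$ for every $r$
of rank $n-1$.
\item[(b)] For $n \ge 2$, $\Theta$ is an anisotropic sheaf on
$P_{\le n-2}$ over $K'$.
\end{itemize}
\end{theorem}

The proof is based on two lemmas.

\begin{lemma} \label{lem:generic}
We have $B(v,cv) \ne 0$ for every nonzero $v \in \eE_{\hat{0}}$.
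\end{lemma}

\begin{proof}
After clearing denominators, write
$v_y = \sum_\alpha c^\alpha v_{y,\alpha}$, where the $c^\alpha$ are
monomials and the $v_{y,\alpha}$ are defined over $K$. Since the
characteristic is two,
\[ B(v,cv) = \sum_{y,\alpha} c_y c^{2\alpha}
B_y(v_{y,\alpha},v_{y,\alpha}). \]
The monomials $c_yc^{2\alpha}$ are pairwise distinct, and at least one
has a nonzero coefficient.
\end{proof}

Let $\kK$ be the kernel of $\pi_0$. Note that $\kK_r = Z_r(\fF)$, so that
$B$ vanishes on $\kK_r \times \kK_r$, and that
$\Theta_p = \{v \in \kK_p : cv \in \kK_p\}$. We set $e_p = \dim \eE_p$
and $f_p = \dim \fF_p$.

\begin{lemma} \label{lem:CM}
The sheaves $\eE$, $\fF|_Q$ and $\kK$ are Cohen--Macaulay on $Q$.
Moreover, $\dim Z_p(\eE) = e_p$ and $\dim Z_p(\fF|_Q) = e_p - f_p$ for
$p \in Q$.
\end{lemma}

\begin{proof}
We have $C^p(\eE) = \bigoplus_{y>p} \fF_y \otimes C^{p,y}$. Hence, $\eE$
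is Cohen--Macaulay and $v \mapsto ((v_y)_{y>r})_{r \ge p}$ is an
isomorphism $\eE_p \to Z_p(\eE)$.

The complex $C^p(\fF|_Q)$ is obtained from $C^p(\fF)$ by deleting its top
term, which is $\eE_p$. Hence, $\fF|_Q$ is Cohen--Macaulay and
$Z_p(\fF|_Q)$ is the image of the top differential of $C^p(\fF)$. By
condition (i), this image has dimension $e_p - f_p$.

The map $\pi_0$ is surjective by~(\ref{eq:generate}). Under the
isomorphism above, the map $Z_p(\eE) \to Z_p(\fF|_Q)$ which it induces is
the top differential of $C^p(\fF)$, so it is surjective too. The long
exact homology sequence of $0 \to \kK \to \eE \to \fF|_Q \to 0$ now shows
that $\kK$ is Cohen--Macaulay.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
If $v \in \Theta_r$, then $v$ and $cv$ lie in $\kK_r$. Thus,
$B(v,cv) = 0$ and $v = 0$ by Lemma~\ref{lem:generic}. Since
$e_r = \dim Z_r(\fF) + f_r = 2f_r$, the map $\pi$ is bijective at every
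$r$. By~(\ref{eq:generate}), applied to $\fF|_Q$, it is surjective at
every $p \in Q$. This proves (a).

For (b), consider the long exact homology sequence of
\begin{equation} \label{eq:ses}
0 \to \Theta \to \eE \to \fF|_Q \oplus \fF|_Q \to 0.
\end{equation}
By Lemma~\ref{lem:CM} and part (a), it shows that $\Theta$ is
Cohen--Macaulay on $P_{\le n-2}$ and that
\[ 0 \to Z_p(\eE) \to Z_p(\fF|_Q) \oplus Z_p(\fF|_Q) \to Z_p(\Theta)
\to 0 \]
is exact. Therefore,
$\dim Z_p(\Theta) = 2(e_p-f_p) - e_p = e_p - 2f_p = \dim \Theta_p$. This
is condition (i).

We now construct the forms required by condition (ii). Fix $w$ of rank
$n-2$. Since $\kK$ is Cohen--Macaulay, every $v \in \kK_w$ can be written
as $\sum_{r>w} u_r$ with $u_r \in \kK_r$. We call $(u_r)$ a \emph{lift}
of $v$. For $v, v' \in \Theta_w$ with lifts $(u_r)$ and $(u'_r)$, we set
\[ B'_w(v,v') = \sum_{r>w} B(u_r,cu'_r). \]
This expression is symmetric and bilinear in the lifts. To see that it
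does not depend on them, suppose that $(u_r)$ is a lift of zero. Each
$y>w$ lies above exactly two elements $r>w$, and the two corresponding
$u_r$ must have the same $y$-component, say $z_y$. Thus,
$u_r = (z_y)_{y>r}$ for every $r>w$. Setting $z = (z_y)_{y>w}$, we get
\[ \sum_{r>w} B(u_r,cu'_r) = \sum_{r>w} B(z,cu'_r) = B(z,cv'). \]
Because $v' \in \Theta_w$, the vector $cv'$ lies in $\kK_w$ and has a
lift $(u''_r)$. Then $B(z,cv') = \sum_r B(u_r,u''_r) = 0$, since $B$
vanishes on each $\kK_r \times \kK_r$. Hence, $B'_w$ is well defined.

In characteristic two, the function $v \mapsto B(v,cv)$ is additive.
Therefore,
\[ B'_w(v,v) = \sum_{r>w} B(u_r,cu_r) = B(v,cv), \]
which is nonzero for $v \ne 0$ by Lemma~\ref{lem:generic}.

Finally, let $p$ have rank $n-3$ and let $(v_w)$ and $(v'_w)$ belong to
$Z_p(\Theta)$. These are cycles of degree $n-2$ in $C^p(\kK)$, and hence
boundaries. So there exist $u_r, u'_r \in \kK_r$, for $r>p$, such that
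$v_w = \sum_{r>w} u_r$ and $v'_w = \sum_{r>w} u'_r$ for all $w>p$
simultaneously. Each $r>p$ lies above exactly two such $w$. Thus,
\[ \sum_{w>p} B'_w(v_w,v'_w) = \sum_{r>p} 2B(u_r,cu'_r) = 0, \]
and condition (ii) holds.
\end{proof}

The next statement explains our terminology. For a sheaf $\fF$ on a poset
$P$ of rank $n$, let
\[ h(\fF,x) = \sum_{\sigma \in \sd(P)} \dim (\fF_{\max\sigma}) \,
x^{|\sigma|} (1-x)^{n-|\sigma|}. \]
For the constant sheaf this is $h(\sd(P),x)$.

\begin{proposition} \label{prop:numerical}
Let $\fF$ be anisotropic and $n \ge 2$. Set $\theta(x) = x h(\Theta,x)$,
where $\Theta$ is regarded as a sheaf on $P_{\le n-2}$, and
$a(x) = h(\fF|_Q,x) - \theta(x)$. Then $a(x)$ and $\theta(x)$ are
symmetric, with centers $(n-1)/2$ and $n/2$, and
\[ h(\fF,x) = (1+x) \, a(x) + 2\theta(x). \]
\end{proposition}

\begin{proof}
Separating the chains which contain an element of rank $n$, and then
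using~(\ref{eq:ses}), we get
\begin{align*}
h(\fF,x) &= (1-x) h(\fF|_Q,x) + x h(\eE,x), \\
h(\eE,x) &= 2h(\fF|_Q,x) + (1-x) h(\Theta,x).
\end{align*}
These give the displayed formula. By Theorem~\ref{thm:theta}, it remains
to show that $h(\fF,x)$ is symmetric with center $n/2$ for every
anisotropic sheaf. Write
$h(\fF,x) = \sum_p f_p \, g_p(x) (1-x)^{n-\rho(p)}$, where
$g_{\hat{0}} = 1$ and $g_p$ is $x$ times the $h$-polynomial of the order
complex of $(\hat{0},p)$ for $p > \hat{0}$. The Dehn--Sommerville
equations give
$x^{\rho(p)} g_p(1/x) = \sum_{z \le p} g_z(x)(1-x)^{\rho(p)-\rho(z)}$.
Condition (i) gives $\sum_{p \ge z} (-1)^{n-\rho(p)} f_p = f_z$.
Together, these imply that $x^n h(\fF,1/x) = h(\fF,x)$.
\end{proof}

Thus, $\fF|_Q$ behaves numerically like a ball with theta polynomial
$xh(\Theta,x)$, and $\fF$ like the double of that ball.

\section{Vanishing of $\ell^2$-homology}
\label{sec:vanish}

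This section proves the main result of the paper.

\begin{theorem} \label{thm:main}
Let $P$ be a Gorenstein* poset of rank $n \ge 1$, let $L = \sd(P)$ and
let $W = W_L$. For every $j \ne n/2$:
\begin{itemize}
\item[(a)] $\dim H_j(W_i;\FF_2) / [W:W_i] \to 0$ as $i \to \infty$;
\item[(b)] $b_j(L) = 0$.
\end{itemize}
In particular, the Singer conjecture holds for the barycentric
subdivision of every regular cell decomposition of a sphere.
\end{theorem}

We first prove a vanishing result for a finite complex of vector spaces.
Let $P$ be a cell poset of rank $n$ and let $R$ be a commutative
$\FF_2$-algebra with given elements $c_p$, for $p \in P_+$. Denote the
standard basis of $R^2$ by $\varepsilon_0, \varepsilon_1$. For a chain
$\sigma \in \sd(P)$, set
\[ U_\sigma = U_{\sigma,1} \otimes_R \cdots \otimes_R U_{\sigma,n}
\subseteq (R^2)^{\otimes n}, \]
where $U_{\sigma,k} = R(\varepsilon_0 + c_p\varepsilon_1)$ if $\sigma$
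contains an element $p$ of rank $k$, and $U_{\sigma,k} = R^2$ otherwise.
These are free $R$-modules, and $U_\sigma \subseteq U_\tau$ for
$\tau \subseteq \sigma$. Let $T(P;R)$ be the chain complex with
\[ T_j(P;R) = \bigoplus_{|\sigma|=j} U_\sigma, \]
whose differential is the sum of the inclusions
$U_\sigma \to U_{\sigma \sm \{p\}}$, for $p \in \sigma$.

When $R$ is a field and $\fF$ is a sheaf over a subfield, we define
$T(P,\fF;R)$ in the same way, with $\fF_{\max\sigma} \otimes U_\sigma$ in
place of $U_\sigma$ and with the inclusions tensored with the restriction
maps. This construction is exact in $\fF$.

\begin{proposition} \label{prop:twisted}
Let $\fF$ be an anisotropic sheaf over $K$ on a cell poset $P$ of rank
$n$, and let $\KK = K(c_p : p \in P_+)$, where the $c_p$ are
indeterminates. Then $H_j(T(P,\fF;\KK)) = 0$ for $j \ne n/2$.
\end{proposition}

\begin{proof}
For $n=0$ the complex is concentrated in degree zero. Let $n \ge 1$ and
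keep the notation of Section~\ref{sec:theta}. We write $U'_\sigma$ for
the spaces associated to $Q$, which have $n-1$ tensor factors.

The chains with no element of rank $n$ span a subcomplex. Because their
last tensor factor is $\KK^2$, this subcomplex is
$T(Q,\fF|_Q \oplus \fF|_Q;\KK)$. Every other chain has the form
$\sigma \cup \{y\}$, where $\sigma \in \sd(Q)$ and $y > \max\sigma$. It
contributes
$\fF_y \otimes U'_\sigma \otimes (\varepsilon_0 + c_y\varepsilon_1)$, and
the sum of these spaces over $y$ is $\eE_{\max\sigma} \otimes U'_\sigma$.
The part of the differential which deletes $y$ is $\pi \otimes 1$, and
the remaining part is the differential of $T(Q,\eE;\KK)$. Thus,
$T(P,\fF;\KK)$ is the mapping cone of the map induced by $\pi$. Since
$\pi$ is surjective,
\[ H_j(T(P,\fF;\KK)) \cong H_{j-1}(T(Q,\Theta;\KK)). \]

For $n=1$ we have $\Theta=0$ and we are done. For $n \ge 2$, the sheaf
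$\Theta$ vanishes in rank $n-1$, so that
$T(Q,\Theta;\KK) = T(P_{\le n-2},\Theta;\KK) \otimes \KK^2$. Therefore,
\begin{equation} \label{eq:recursion}
H_j(T(P,\fF;\KK)) \cong H_{j-1}(T(P_{\le n-2},\Theta;\KK))^{\oplus 2}.
\end{equation}
By Theorem~\ref{thm:theta}, $\Theta$ is anisotropic over $K'$, and the
$c_p$ with $\rho(p) \le n-2$ are algebraically independent over $K'$. By
induction and extension of scalars, the right-hand side
of~(\ref{eq:recursion}) vanishes unless $j-1 = (n-2)/2$.
\end{proof}

The following well known lemma lets us pass to finite covers. Let
$\Lambda = \FF_2[c_1,\dots,c_m]$, with field of fractions $\KK$, and let
$\Lambda_q = \Lambda/(c_1^q-1,\dots,c_m^q-1)$.

\begin{lemma} \label{lem:rank}
For every complex $T$ of finitely generated free $\Lambda$-modules and
every $j$, as $q \to \infty$,
\[ \dim_{\FF_2} H_j(T \otimes \Lambda_q) \le
q^m \dim_\KK H_j(T \otimes \KK) + O(q^{m-1}). \]
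\end{lemma}

\begin{proof}
It suffices to show that a matrix over $\Lambda$ of rank $k$ over $\KK$
induces a map over $\Lambda_q$ of $\FF_2$-rank at least
$kq^m - O(q^{m-1})$. Choose a $k \times k$ submatrix with determinant
$f \ne 0$. Its cokernel over $\Lambda_q$ is a quotient of
$(\Lambda_q/(f))^k$. Fix a term order. Then $\Lambda_q/(f)$ is spanned by
the monomials which have all exponents less than $q$ and are not
divisible by the leading monomial of $f$. There are at most
$\deg(f) \, q^{m-1}$ of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m = |P_+|$, index the variables of $\Lambda$ by $P_+$ and let $q$ be
a power of 2. We let $W$ act on
$\Omega_q = (\ZZ/q)^{P_+} \times \{0,1\}^n$ as follows. The generator
$s_p$ sends $(\alpha,\delta)$ to the pair obtained by adding
$(-1)^{\delta_{\rho(p)}}$ to $\alpha_p$ and switching
$\delta_{\rho(p)}$. These maps are involutions, and those of different
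ranks commute, so we do get an action of $W$. Each $W_\sigma$ acts
freely, since it acts freely on $\{0,1\}^n$. The elements of $W$ which
act trivially on $\{0,1\}^n$ form a subgroup of index $2^n$, which acts
by translations on each of the $2^n$ copies of $(\ZZ/q)^{P_+}$. Hence,
$W$ acts on $\Omega_q$ through a finite 2-group.

We identify $\FF_2[\Omega_q]$ with $(\Lambda_q^2)^{\otimes n}$ by
\[ (\alpha,\delta) \mapsto c^\alpha \, \varepsilon_{\delta_1} \otimes
\cdots \otimes \varepsilon_{\delta_n}. \]
Then $s_p$ acts on the factor in position $\rho(p)$ by exchanging
$\varepsilon_0$ and $c_p\varepsilon_1$. The sums of the elements of the
$W_\sigma$-orbits therefore form an $\FF_2$-basis of $U_\sigma$. An orbit
sum is the sum of the two $W_{\sigma \sm \{p\}}$-orbit sums which it
contains. By the description of $X(\Omega_q)$ in
Section~\ref{subsec:coxeter}, its mod 2 cellular chain complex is thus
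$T(P;\Lambda_q) = T(P;\Lambda) \otimes \Lambda_q$.

Fix $j \ne n/2$. By Example~\ref{ex:constant} and
Proposition~\ref{prop:twisted}, we have $H_j(T(P;\KK)) = 0$. Since
$|\Omega_q| = 2^nq^m$, Lemma~\ref{lem:rank} gives
\[ \frac{\dim H_j(X(\Omega_q);\FF_2)}{|\Omega_q|} = O(1/q). \]
Hence, $\Omega_q$ has a $W$-orbit $O$ for which
$\dim H_j(X(O);\FF_2)/|O|$ satisfies the same bound.

For all large $i$, the group $W_i$ acts trivially on $\Omega_q$. Then
$W_i \backslash \Sigma$ is a regular cover of $X(O)$ whose deck group $G$
is a 2-group of order $[W:W_i]/|O|$. All composition factors of the
$G$-module $\FF_2[G]$ are trivial, so that
$\dim H_j(W_i;\FF_2) \le |G| \dim H_j(X(O);\FF_2)$. It follows that
\[ \limsup_{i \to \infty} \frac{\dim H_j(W_i;\FF_2)}{[W:W_i]} = O(1/q). \]
Letting $q \to \infty$ proves (a). Part (b) follows from (a)
and~(\ref{eq:luck}), because
$\dim H_j(W_i;\QQ) \le \dim H_j(W_i;\FF_2)$.
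\end{proof}

\begin{example} \label{ex:polygon} \rm
Let $P$ be the face poset of the boundary of a $k$-gon, with the constant
sheaf. Then $\Theta_{\hat{0}}$ is the space of solutions of
$\sum v_y = \sum c_yv_y = 0$, which has dimension $k-2$.
By~(\ref{eq:recursion}), $H_1(T(P;\KK))$ has dimension $2(k-2)$. Dividing
by $2^n = 4$ gives $(k-2)/2$, which is the first $\ell^2$-Betti number of
the reflection group of a right-angled $2k$-gon.
\qed
\end{example}

\begin{corollary} \label{cor:CW}
We have $b_j(\sd(\mathcal C)) = 0$ for every regular cell complex
$\mathcal C$ of dimension $d \ge 0$ and every $j > d/2 + 1$.
\end{corollary}

\begin{proof}
Build $\mathcal C$ one cell at a time, in order of dimension. Adding a
cell of dimension $e \le d$ attaches a cone over the barycentric
subdivision $E$ of its boundary, which is an induced subcomplex. By
Theorem~\ref{thm:main}, $b_k(E) = 0$ for $k \ne e/2$; this is also true
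for $e=0$. By (B) and (C), $b_j$ remains zero at each step for
$j > d/2+1$.
\end{proof}

\section{Triangulations and locality}
\label{sec:local}

The formula~(\ref{eq:locality}) is used in~\cite{Ath22} to transfer
properties of barycentric subdivisions to other triangulations. This
section does the same for the Singer conjecture.

Let $\Gamma$ be a flag triangulation of a $(k-1)$-dimensional ball, such
that $\partial\Gamma$ is an induced subcomplex. Attaching a cone over
$\partial\Gamma$ gives a flag sphere $\widehat\Gamma$, and we define
\[ \theta^{(2)}(\Gamma,x) = b(\widehat\Gamma,x). \]
We also set $\theta^{(2)}(\{\varnothing\},x) = 1$. Since
$h(\widehat\Gamma,x) = (1+x)h(\partial\Gamma,x) + \theta(\Gamma,x)$, fact
(A) gives $\theta^{(2)}(\Gamma,-1) = 2^{-k}\theta(\Gamma,-1)$. Thus, at
$x=-1$, the formula of the following theorem reduces
to~(\ref{eq:locality}).

\begin{theorem} \label{thm:local}
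Let $\Delta'$ be a flag triangulation of an $(n-1)$-dimensional homology
sphere $\Delta$, such that $\partial\Delta'_F$ is an induced subcomplex
of $\Delta'_F$ for every nonempty $F \in \Delta$. Suppose that, for every
nonempty $F$ with $n-|F|$ even, either $\Delta'_F$ has exactly one
interior vertex or $b(\partial\Delta'_F,x) = 0$. Then
\[ b(\Delta',x) = \sum_{F \in \Delta} \theta^{(2)}(\Delta'_F,x) \,
b(\sd(\link_\Delta(F)),x). \]
\end{theorem}

\begin{proof}
Since the triangulation is geometric, each $\Delta'_F$ is an induced
subcomplex of $\Delta'$ and hence is flag. By our assumption on the
boundaries, every nonempty face of $\Delta'$ has the same carrier as one
of its vertices.

We cone off the faces of $\Delta$ one at a time. For a subcomplex
$\Pi \subseteq \Delta$, take a new vertex $v_F$ for each
$F \in \Delta \sm \Pi$. Let $\Delta'(\Pi)$ consist of the sets
$G \cup \{v_{F_1},\dots,v_{F_k}\}$, where $G \in \Delta'$ has carrier
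$F_0 \in \Pi$ and $F_0 \subsetneq F_1 \subsetneq \cdots \subsetneq F_k$.
By the previous paragraph, this complex is flag. We have
$\Delta'(\Delta) = \Delta'$ and $\Delta'(\{\varnothing\}) = \sd(\Delta)$.

Let $F$ be a nonempty facet of $\Pi$ and set $\Gamma = \Delta'_F$. Let
$N \cong \sd(\link_\Delta(F))$ be the complex induced on the vertices
$v_{F'}$ with $F' \supsetneq F$. It suffices to prove that
\begin{equation} \label{eq:step}
b(\Delta'(\Pi),x) = b(\Delta'(\Pi \sm \{F\}),x) +
\theta^{(2)}(\Gamma,x) \, b(N,x).
\end{equation}
Let $A$ be obtained from $\Delta'(\Pi)$ by deleting the interior vertices
of $\Gamma$, and let $E = \partial\Gamma \ast N$. Then
\[ \Delta'(\Pi) = A \cup (\Gamma \ast N), \qquad
\Delta'(\Pi \sm \{F\}) = A \cup (v_F \ast E). \]
Both are unions of two induced subcomplexes which meet in $E$.

Suppose first that $\Gamma$ has exactly one interior vertex. Then
$\Gamma$ is the cone over $\partial\Gamma$, so the two unions are
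isomorphic. Moreover, $\widehat\Gamma$ is a suspension, and
$\theta^{(2)}(\Gamma,x) = 0$ by (B). Thus, (\ref{eq:step}) holds.

Otherwise, either $n-|F|$ is odd, in which case $b(N,x) = 0$ by
Theorem~\ref{thm:main}, or $b(\partial\Gamma,x) = 0$. In both cases
$b(E,x) = 0$. By (B) and (C),
\[ b(\Delta'(\Pi),x) - b(\Delta'(\Pi \sm \{F\}),x) =
b(\Gamma,x) \, b(N,x). \]
This proves~(\ref{eq:step}) if $b(N,x) = 0$. If
$b(\partial\Gamma,x) = 0$, then $b(\widehat\Gamma,x) = b(\Gamma,x)$ by
(B) and (C), and~(\ref{eq:step}) follows again.
\end{proof}

\begin{corollary} \label{cor:local}
Let $\Delta'$ be a flag triangulation of an $(n-1)$-dimensional homology
sphere $\Delta$, such that $\partial\Delta'_F$ is an induced subcomplex
of $\Delta'_F$ for every nonempty $F \in \Delta$. Suppose that
$\Delta'_F$ has exactly one interior vertex whenever $n-|F|$ is even and
$|F| \notin \{0,2,4\}$. Then $b_j(\Delta') = 0$ for $j \ne n/2$.
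\end{corollary}

\begin{proof}
For $|F| \in \{2,4\}$, fact (D) shows that $b(\partial\Delta'_F,x) = 0$
and that $\theta^{(2)}(\Delta'_F,x)$ is a scalar multiple of $x^{|F|/2}$.
Hence, Theorem~\ref{thm:local} applies. By Theorem~\ref{thm:main},
$b(\sd(\link_\Delta(F)),x)$ is zero if $n-|F|$ is odd, and is a scalar
multiple of $x^{(n-|F|)/2}$ otherwise. The terms for which $\Delta'_F$
has exactly one interior vertex vanish. All remaining terms are scalar
multiples of $x^{n/2}$.
\end{proof}

Note that the faces of odd codimension may be triangulated in any flag
way which keeps their boundaries induced.

\begin{question} \label{que:local}
Does the formula of Theorem~\ref{thm:local} hold without the assumption
on the faces of even codimension?
\end{question}

\end{document}
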